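\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}
\newcommand{\St}{\mathbb S}
\newcommand{\m}{\mathfrak m}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\abar}{\overline{\alpha}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Periodic $2$-primary Mahowald invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
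We compute the $2$-primary Mahowald invariants of seven infinite families of $v_1$-periodic elements. The values are $v_2$-periodic families. We prove the conjectured inequality $|R(\alpha)| \leq 3|\alpha|$ for every element $\alpha$ of positive stem that is detected in the $K$-local sphere, and we show that equality holds infinitely often. As a consequence, the redshift conjecture of Mahowald and Ravenel holds at height one and the prime $2$, after passage to subfamilies. Lower bounds come from $C_2$-equivariant self-maps. Upper bounds come from the ramification of the Morava stabilizer group acting on a Tate construction.
\end{abstract}

\maketitle

\section{Introduction}

This article extends computations of $2$-primary Mahowald invariants from a range of stems to infinite periodic families. The Mahowald invariant $R(\alpha)$ of a non-zero stable homotopy element $\alpha$ lies in a stem $|R(\alpha)|$ that is at least $2|\alpha|$ \cite{Jones}. Mahowald and Ravenel made two conjectures about it \cite{MR}. The first, which is equivalent to the Bredon--L\"offler conjecture \cite{BG}, is that $|R(\alpha)| \leq 3|\alpha|$ when $|\alpha| > 0$. The second, the redshift conjecture, is that $R$ carries $v_n$-periodic families to $v_{n+1}$-periodic families.

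Belmont and Isaksen \cite[Table 1]{BI} obtained $R(\alpha)$ for most $\alpha$ through the $11$-stem from the $\R$-motivic stable stems. Behrens \cite{Beh07} had treated this range by other means, and Zhang and Zhang \cite{ZZ} treat most elements through the $26$-stem. At odd primes, $R(\alpha_i)$ contains $\beta_i$ for $p \geq 5$ \cite{MR} \cite{Sad}, and for some congruence classes of $i$ when $p = 3$ \cite{Beh06}. At the prime $2$, the invariants of the powers of $2$ are known \cite{MR}. For $v_1$-periodic families, we know only of the $\mathit{tmf}$-based approximations of Quigley \cite{Qui}.

The method of \cite{BI} is confined to the region in which $\R$-motivic and $C_2$-equivariant stable stems agree. The elements that we need lie far outside of this region, so we work $C_2$-equivariantly.

\subsection{Lower bounds}

Behrens and Carlisle \cite[Section 8]{BC} explained how equivariant self-maps lead to redshift, under further hypotheses. The existence of such self-maps is the subject of the periodicity theorem of Burklund, Hausmann, Levy, and Meier \cite{BHLM}. In Section \ref{sctn:self} we use this mechanism to prove an estimate at all heights.

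\begin{thm}\label{thm:lower}
Let $n \geq 1$, and let $\{\alpha_t\}$ be a $v_n$-periodic family. There is a constant $c$ such that every non-zero $\alpha_t$ satisfies
\[
|R(\alpha_t)| \geq \frac{2^{n+1}-1}{2^n-1}\,|\alpha_t| - c.
\]
\end{thm}

\subsection{Upper bounds}

Self-maps produce candidates for Mahowald invariants. The main problem is to exclude all higher stems. Section \ref{sctn:upper} proves the first conjecture for a class of elements that includes the image of $J$ and the $\mu$ family. Here $L_1 S$ is the $K$-local sphere.

\begin{thm}\label{thm:upper}
If $|\alpha| > 0$ and $\alpha$ has non-zero image in $\pi_* L_1 S$, then $|R(\alpha)| \leq 3|\alpha|$.
\end{thm}

For elements of Adams--Novikov filtration one, the argument is close to the $BP$-based computations of \cite{MR}, \cite{Sad}, and \cite{Beh07}. Filtration three requires a different argument, which uses two subgroups of the height two stabilizer group.

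\subsection{Mahowald invariants}

The notation $v_1^N \alpha$ and $v_2^N \gamma$ refers to the periodic families that start at $\alpha$ and $\gamma$; see Definition \ref{defn:vN}. For instance, $v_1^{4k}\eta^2$ and $v_1^{4k}\nu$ are the families of Adams \cite{Adams} that are usually called $\eta\mu_{8k+1}$ and $\zeta_{8k+3}$.

\begin{thm}\label{thm:table}
There is a power of two $N_0$ such that
\[
v_2^N \gamma \in R(v_1^N \alpha)
\]
for every row of Table \ref{tab:main} and every multiple $N \geq 0$ of $N_0$.
\end{thm}

\begin{table}[ht]
\caption{Periodic families of Mahowald invariants}\label{tab:main}
\begin{tabular}{llll}
\toprule
$\alpha$ & $\gamma$ & $|v_1^N\alpha|$ & $|R(v_1^N\alpha)|$ \\
\midrule
$\eta^2$ & $\nu^2$ & $2N+2$ & $6N+6$ \\
$2\nu$ & $\eta\sigma+\epsilon$ & $2N+3$ & $6N+8$ \\
$4\nu$ & $\nu^3$ & $2N+3$ & $6N+9$ \\
$\sigma$ & $\sigma^2$ & $2N+7$ & $6N+14$ \\
$2\sigma$ & $\eta_4$ & $2N+7$ & $6N+16$ \\
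$2\zeta_{11}$ & $q$ & $2N+11$ & $6N+32$ \\
$4\zeta_{11}$ & $\eta q$ & $2N+11$ & $6N+33$ \\
\bottomrule
\end{tabular}
\end{table}

Here $\eta_4$ and $q$ are suitable members of the cosets $R(2\sigma)$ and $R(2\zeta_{11})$. The case $N = 0$ comes from \cite{BI} and \cite{Beh07}, and it is an input to the proof. Three of the rows attain the bound of Theorem \ref{thm:upper}. The same pattern occurs inside every $v_1$-periodic family.

\begin{thm}\label{thm:redshift}
Let $\{\alpha_t\}$ be a $v_1$-periodic family whose members are non-zero in $\pi_* L_1 S$. Then $|R(\alpha_t)| - 3|\alpha_t|$ is bounded. Moreover, there are a member $\alpha$, an element $\gamma$, and an integer $N_0 > 0$ such that, for all multiples $N \geq 0$ of $N_0$, the element $v_1^N\alpha$ belongs to the family and $v_2^N\gamma \in R(v_1^N\alpha)$.
\end{thm}

Theorems \ref{thm:table} and \ref{thm:redshift} are proved in Section \ref{sctn:values}.

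Our results fall short of the two conjectures in the following ways. We have no upper bound for elements that vanish in $\pi_* L_1 S$, so for $n \geq 2$ we obtain only half of redshift. We also do not determine $N_0$. Some divisibility is necessary, since $R(\eta\mu_9)$ lies in the $28$-stem \cite{Beh07}. Finally, for the families that start at elements such as $\eta$, $\nu$, and $4\sigma$, we determine the stems only up to a bounded error.

\section{Notation}

All spectra are localized at $2$, and $\pi_m$ is the classical stable stem. As in \cite{BI}, the $C_2$-equivariant sphere $S^{s,w}$ has dimension $s$ and $w$ sign coordinates, and $w$ is called the weight. The functors $U$, $\Phi$, and $D$ are the underlying spectrum, the geometric fixed points, and the dual. The kernel of $U$ on homotopy groups consists of the multiples of $\rho \in \pi^{C_2}_{-1,-1}$. For finite $X$,
\begin{equation}\label{eq:Phi}
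[\Phi X, \Phi Y] = \colim_j \, [S^{-j,-j} \wedge X, Y]^{C_2},
\end{equation}
with the colimit taken along $\rho$. The Hopf maps $\hat\eta \in \pi^{C_2}_{1,1}$ and $\hat\nu \in \pi^{C_2}_{3,2}$ have underlying maps $\eta$ and $\nu$, and geometric fixed points $\pm 2$ and $\eta$.

Let $P_j = (S^{j,j})_{hC_2}$ be the stunted projective spectrum with bottom cell in dimension $j$, and let $P_j^k$ be its $k$-skeleton. Isotropy separation gives a map $\iota: S \to \Sigma P_{-w}$ and an exact sequence
\begin{equation}\label{eq:isotropy}
\pi_{m+1} \to \pi_m P_{-w} \xrightarrow{\tr} \pi^{C_2}_{m+w,w} \xrightarrow{\Phi} \pi_m \xrightarrow{\iota} \pi_m \Sigma P_{-w}.
\end{equation}
A \emph{lift} of $\alpha \in \pi_m$ of weight $w$ is an element $\beta \in \pi^{C_2}_{m+w,w}$ with $\Phi\beta = \alpha$. By \cite{BG}, $R(\alpha)$ consists of the elements $U\beta$, where $\beta$ ranges over the lifts of largest weight.

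\subsection{The $K$-local sphere}\label{subsctn:K}

We recall some standard facts \cite{Bou} \cite{MRW} \cite[Chapter 5]{Rav86}. Let $L_0$ be rationalization, and let $L_1$ be $KU$-localization. By the height one telescope theorem, $L_1$ is the finite localization away from the spectra of type $2$. If $Y$ is rationally trivial, then $L_1 Y$ is the fiber of $\psi^3 - 1$ on $KO \wedge Y$.

For $m \geq 2$, the map $\pi_m \to \pi_m L_1 S$ is onto. The target is cyclic of order $2^{\ord_2(m+1)+1}$ if $m \equiv 3 \pmod 4$. The remaining groups are $\F_2$-vector spaces with basis $\eta\rho_{8k-1}$, $\eta^2\rho_{8k-1}$, $\mu_{8k+1}$, and $\eta\mu_{8k+1}$. The elements $\eta^2\mu_{8k+1}$ are non-zero, where $\mu_1 = \eta$.

Let $\Ext^{f,t}(Y)$ be the Adams--Novikov $E_2$-page of $Y$. For $i$ odd, put $z_i = v_1^i$ and $j(i) = 1$. For $i$ divisible by $4$, put $z_i = (v_1^4 + 8v_1v_2)^{i/4}$ and $j(i) = \ord_2(i)+2$. Then $z_i$ is primitive modulo $2^{j(i)}$, and $\Ext^{1,2i}(S)$ is cyclic of order $2^{j(i)}$ on $\abar_i = d(z_i)/2^{j(i)}$. The classes $\abar_{4k}$ and $\abar_{4k+1}$ detect $\rho_{8k-1}$ and $\mu_{8k+1}$.

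\subsection{Periodic families}

Put $d_n = 2^{n+1}-2$. Let $y$ be a $v_n$-self-map of a finite spectrum $M$ of type at least $n$. A \emph{$v_n$-periodic family} is a sequence $\alpha_t = g y^t h$ for $t \geq 0$, where $h: S^m \to M$ and $g: M \to S$.

Call $y$ \emph{normalized} if its degree is $Nd_n$ with $N$ a power of $2$, the map $K(n)_* y - v_n^N$ is nilpotent, and $K(i)_* y$ is nilpotent for $i > n$. By \cite{HS}, normalized self-maps exist, and any map of finite spectra intertwines suitable iterates of given $v_n$-self-maps. For normalized self-maps, the exponents can be taken to be powers of $2$. We say that a statement holds for \emph{highly divisible} $N$ if it holds for all positive multiples of some power of $2$.

\begin{defn}\label{defn:vN}
Let $n$ be $1$ or $2$, let $m > 0$, and let $\alpha \in \pi_m$ vanish in $\pi_m L_{n-1}S$. Factor $\alpha$ as $gh$ through a finite spectrum of type at least $n$. Define $v_n^N\alpha = g y h$, where $y$ is an iterate of a normalized $v_n$-self-map and has degree $Nd_n$.
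\end{defn}

The element $\alpha$ lifts uniquely to the fiber of $S \to L_{n-1}S$, which is a filtered colimit of finite spectra of type at least $n$. Therefore factorizations exist, and any two of them map to a third. It follows that two sets of choices give the same element $v_n^N\alpha$ for highly divisible $N$.

\section{Equivariant self-maps}\label{sctn:self}

Fix $n \geq 1$. Let $\cC_n$ be the thick ideal of finite $C_2$-spectra $X$ such that $UX$ has type at least $n+1$ and $\Phi X$ has type at least $n$. We need one case of equivariant periodicity, with its degree specified. We claim no originality for the statement; see \cite{BC} and \cite{BHLM}. We include a direct proof, modeled on that of Hopkins and Smith \cite{HS}.

\begin{thm}\label{thm:self}
Every $X$ in $\cC_n$ has a self-map $v: S^{Nd_{n+1},\,N2^{n+1}} \wedge X \to X$ such that $Uv$ is a normalized $v_{n+1}$-self-map and $\Phi v$ is a normalized $v_n$-self-map.
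\end{thm}

\begin{proof}
Call such a map a periodicity map. Let $v$ and $v'$ be commuting periodicity maps of the same degree. By the nilpotence theorem \cite{HS}, some power of $v - v'$ is killed by both $U$ and $\Phi$. This power is divisible by $\rho$ and annihilated by a power of $\rho$, so it is nilpotent. For the same reason, $2$ is nilpotent on $X$. The binomial theorem now gives $v^{2^e} = (v')^{2^e}$ for large $e$.

Applying this to $DX \wedge X'$ shows that any map $X \to X'$ intertwines suitable $2$-power iterates of periodicity maps. Hence the objects that have a periodicity map are closed under cofibers and retracts. They therefore form a thick ideal. By the classification of thick ideals \cite{BS}, it suffices to treat one $X$ for which $UX$ and $\Phi X$ have types exactly $n+1$ and $n$. This is done in Lemmas \ref{lem:vanish}--\ref{lem:identify}.
\end{proof}

\subsection{An example}

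Let $A$ be the Steenrod algebra, and let $\Lambda \subset A(n+1)$ be the exterior algebra on $Q_0, \dots, Q_{n+1}$. For each $d$, J.~Smith constructed an idempotent $e$ in some $\Z_{(2)}[\Sigma_j]$ such that $eV^{\otimes j} \neq 0$ exactly when the $\F_2$-vector space $V$ has dimension at least $d$ \cite[Appendix C]{Rav92}. Suppose that $V$ is a $d$-dimensional module over a finite sub-Hopf algebra of $A$, and that $V$ has a non-zero free summand with complement $V'$. Then $eV^{\otimes j}$ is free, because $e(V')^{\otimes j} = 0$.

Let $Z$ be the projective space of $2^{n+1}$ copies of the real regular representation, with a disjoint basepoint. Its underlying space is $\R P^{2^{n+2}-1}_+$, and its fixed set consists of two copies of $\R P^{2^{n+1}-1}$ and the basepoint. Both have reduced cohomology of dimension $d = 2^{n+2}$. Put $X_0 = eZ^{\wedge j}$. Then $H^*UX_0$ is $Q_i$-acyclic for $i \leq n$, and $H^*\Phi X_0$ is $Q_i$-acyclic for $i < n$. The Atiyah--Hirzebruch spectral sequences for $K(n+1)_*UZ$ and $K(n)_*\Phi Z$ collapse for dimension reasons, so they also collapse for $X_0$. Hence $UX_0$ and $\Phi X_0$ have types $n+1$ and $n$.

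The cohomology of a large product of large real projective spaces has a free $A(n)$-summand. Applying Smith's construction to the corresponding product of complex projective spaces gives a non-zero even complex $X_1$ whose cohomology is free over $A(n+1)/\!/\Lambda$. Any tensor product with $H^*X_1$ is induced (equivalently, coinduced) from $\Lambda$ to $A(n+1)$. It is also $P^s_t$-acyclic for $0 < s < t$ and $s+t \leq n+2$. Give $X_1$ the trivial action, and put
\[
X = X_0 \wedge X_1, \qquad T = DX \wedge X, \qquad O_w = (S^{w,w} \wedge DT)_{hC_2}.
\]

Let $B = H^*O_0$ and $F = H^*D\Phi T$. The Borel cohomology of $Z$ is free over $H^*BC_2 = \F_2[x]$ by the projective bundle theorem. Freeness passes to smash products, retracts, and duals, so $B$ is free. The localization theorem and the Thom isomorphism give
\[
B[x^{-1}] = F \otimes \F_2[x^{\pm 1}], \qquad H^*O_w = x^wB, \qquad B/xB = H^*DUT.
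\]
Put $G_w = x^wB/x^{w+1}B$ and $W_w = B[x^{-1}]/x^wB$.

Write $H^{m,f}(\Gamma; M) = \Ext_\Gamma^{f,f+m}(\F_2, M)$, so that an element of $M$ of degree $j$ has stem $-j$. By Lin's theorem \cite{Lin}, the Adams spectral sequences for the stable cohomotopy of the $O_w$ form a multiplicative spectral sequence
\begin{equation}\label{eq:ASS}
H^{m,f}(A; x^wB) \implies \pi^{C_2}_{m+w,w}T.
\end{equation}
It converges because its terms are profinite. The unit $\F_2 \to \F_2[x^{\pm 1}]$ is dual to the residue map, so it induces an isomorphism on $H^{*,*}(A;-)$ by \cite{LDMA}. The same then holds for $F \to B[x^{-1}]$, and we obtain an exact sequence
\begin{equation}\label{eq:LES}
H^{m+1,f-1}(A;W_w) \to H^{m,f}(A;x^wB) \to H^{m,f}(A;F) \to H^{m,f}(A;W_w).
\end{equation}

\begin{lemma}\label{lem:vanish}
There are integers $c \geq 0$ and $r \geq n+1$ with the following properties.
\begin{enumerate}
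\item Let $\Gamma$ be $A$ or $A(r)$, and let $M$ be a $\Gamma$-module of finite type in stems at least $b$. Then $H^{m,f}(\Gamma; F \otimes M) = 0$ for $m < fd_n + b - c$. The groups $H^{m,f}(\Gamma; G_w \otimes M)$ and $H^{m,f}(\Gamma; W_w \otimes M)$ vanish for $m+w < fd_{n+1} + b - c$.
\item Restriction from $A$ to $A(r)$ is an isomorphism on $H^{m,f}(-;F)$ for $m \leq fd_n$, and on $H^{m,f}(-;G_w)$ and $H^{m,f}(-;W_w)$ for $m+w \leq fd_{n+1}+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The modules $F$ and $G_0$ are acyclic for all $P^s_t$ with $s<t$ of degree less than $|Q_n|$ and $|Q_{n+1}|$ respectively. The vanishing theorem of \cite{AD} gives (1) for $F$ and $G_w$ when $\Gamma = A$ and $M = \F_2$. Now filter $M$ by degree, and filter $W_w$ by the $G_j$ with $j < w$. Tensoring with $\Hom_{A(r)}(A,\F_2)$ gives (1) for every $A(r)$, with the same $c$. The quotient $\Hom_{A(r)}(A,\F_2)/\F_2$ lies in stems at least $2^{r+1}$. Hence (2) follows from (1) when $2^{r+1} > c + d_{n+1} + 2$.
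\end{proof}

\begin{lemma}\label{lem:class}
For some power of two $N$, there are classes $a_i \in H^{Nd_i,N}(A(r);\F_2)$ for $0 \leq i \leq n+1$ that restrict to $v_i^N$ on $\Lambda$, and a class
\[
v \in H^{Nd_n,N}(A; x^kB), \qquad k = N2^{n+1},
\]
whose images in $H^{*,*}(A(r);F)$ and $H^{*,*}(A(r);G_k)$ are $a_n \cdot 1$ and $a_{n+1} \cdot x^k$.
\end{lemma}

\begin{proof}
The classes $a_i$ exist for large $N$ \cite{Wil} \cite[Section 4]{HS}. We may also assume that $x^N$ is $A(r)$-invariant. Consider
\[
z = \sum_{i=0}^{n+1} a_i\, x^{N(2^{i+1} - 2^{n+1})} \in H^{Nd_n,N}(A(r); B[x^{-1}]).
\]
Over $\Lambda$, the sum $\sum v_i x^{2^{i+1}}$ is the coboundary of $x$, so $z$ restricts to zero on $\Lambda$. Since $B[x^{-1}]$ is coinduced from $\Lambda$ to $A(n+1)$, the class $z$ restricts to zero on $A(n+1)$.

Thus $z$ is the boundary of a class with coefficients in $J \otimes B[x^{-1}]$, where $J = \Hom_{A(n+1)}(A(r),\F_2)/\F_2$. Taking products, we see that the image of $z^j$ in $H^{*,*}(A(r);W_{jk+1})$ is an iterated boundary of a class in
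\[
H^{j(Nd_n+1),\,j(N-1)}(A(r); J^{\otimes j} \otimes W_{jk+1}).
\]
The module $J$ lies in stems at least $d_{n+1}+2$, so this group vanishes for $j > c+1$ by Lemma \ref{lem:vanish}(1). The same lemma shows that $a_i^j \cdot 1$ vanishes in $H^{*,*}(A(r);F)$ for $i < n$ and large $j$.

Take $j$ to be a large power of $2$, and replace $N$ and $a_i$ by $jN$ and $a_i^j$. Then $a_n \cdot 1$ and $a_{n+1} \cdot x^k$ have the same image in $H^{*,*}(A(r);W_{k+1})$. By Lemma \ref{lem:vanish}(2), they are restrictions of classes over $A$ that have the same image in $H^{*,*}(A;W_{k+1})$. The exact sequence
\[
0 \to x^kB \to B[x^{-1}] \oplus G_k \to W_{k+1} \to 0
\]
provides $v$.
\end{proof}

\begin{lemma}\label{lem:cycle}
The class $v$ can be chosen to be a permanent cycle in \eqref{eq:ASS}.
\end{lemma}

\begin{proof}
We are free to replace $v$ by $v^{2^e}$. By \eqref{eq:LES} and Lemma \ref{lem:vanish}(1), the target of the $j$th differential on $v$ vanishes for $j > c+1$, regardless of $N$. So it suffices to remove one differential at a time.

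Suppose that $v$ survives to the $j$th page, and let $z$ in $E_2$ represent its differential. Write $\ad(z) = vz + zv$. The Leibniz rule shows that $\ad^{2^e-1}(z)$ represents the differential of $v^{2^e}$.

The classes $a_i$ are central. Therefore $\ad$ is zero on $H^{m,f}(A;F)$ and $H^{m,f}(A;G_w)$ in the ranges of Lemma \ref{lem:vanish}(2). In particular, $\ad(z)$ comes from a group $H^{m,f}(A;W_w)$ in \eqref{eq:LES} with $m+w \leq fd_{n+1}$. Induction with the sequences $0 \to G_{w-1} \to W_w \to W_{w-1} \to 0$ shows, for $0 \leq i \leq c+1$, that $\ad^i$ annihilates $H^{m,f}(A;W_w)$ whenever $m+w < fd_{n+1} - c + i$. Hence $\ad^{c+2}(z) = 0$.
\end{proof}

\begin{lemma}\label{lem:identify}
A self-map of $X$ that is represented by $v$ is a periodicity map.
\end{lemma}

\begin{proof}
Call this self-map $v$ as well. Restriction along $S^k \wedge DUT \to O_k$ shows that $Uv$ is represented by the image of $v$ in $H^{*,*}(A;G_k)$.

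By \eqref{eq:Phi}, the identity of $D\Phi T$ comes from an equivariant map $S^{w,w} \wedge DT \to D\Phi T$ for $w \ll 0$. The resulting map $O_w \to D\Phi T$ induces a map from the Adams spectral sequence of $\Phi T$ to \eqref{eq:ASS}. In stems much smaller than $-w$, it is inverse to the middle map of \eqref{eq:LES}. On homotopy groups it is a section of $\Phi$. Hence $\Phi v = \Phi(\rho^{k-w}v)$ is represented by the image of $v$ in $H^{*,*}(A;F)$.

The Adams spectral sequence for $k(i) \wedge \Phi T$ has a vanishing line of slope $1/d_i$. For $i > n$, it follows that the Hurewicz image of $\Phi v$ is nilpotent. For $i = n$, this image agrees with $v_n^N$ modulo higher filtration, so the difference is nilpotent. The same argument applies to $Uv$, with $n+1$ in place of $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Write $\alpha_t = gy^th$, with $y$ a self-map of $M$. By \eqref{eq:Phi}, the retracts of the spectra $\Phi X$ with $X$ in $\cC_n$ form a thick subcategory. It contains a spectrum of type $n$, so it contains $M$. Choose $i: M \to \Phi X$ with retraction $p$, and choose an iterate $v$ of a periodicity map such that $\Phi v \circ i = i \circ y^{t_0}$.

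After replacing $X$ by some $S^{-j,-j} \wedge X$, we have $gp = \Phi\tilde g$ for a map $\tilde g: X \to S$. For $0 \leq t < t_0$, choose an equivariant homotopy element $\tilde h_t$ of $X$ with $\Phi\tilde h_t = iy^th$. Then $\tilde g v^e \tilde h_t$ is a lift of $\alpha_{t+et_0}$. Each factor of $v$ raises the underlying stem and the geometric stem in the ratio $d_{n+1}/d_n$.
\end{proof}

\section{Comparison with $K$-local homotopy}\label{sctn:K}

A lift can be propagated by Theorem \ref{thm:self} if it factors through an object of $\cC_1$. This section studies the obstruction to such a factorization.

Let $C \to S \to LS$ be the finite localization away from $\cC_1$. Thus $C$ is a filtered colimit of objects of $\cC_1$, and all maps from objects of $\cC_1$ to $LS$ are zero.

\begin{lemma}\label{lem:L}
We have $ULS = L_1S$, $\Phi LS = H\Q$, and $(S^{-w,-w} \wedge LS)_{hC_2} = L_1P_{-w}$.
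\end{lemma}

\begin{proof}
The spectrum $UC$ is $L_1$-acyclic. The spectrum $ULS$ is $L_1$-local, because $C_{2+} \wedge M$ belongs to $\cC_1$ when $M$ has type $2$. This proves the first formula. The third follows because acyclic and local spectra are both closed under colimits. Finally, $\Phi C$ is rationally trivial. The spectrum $\Phi LS$ is rational by \eqref{eq:Phi}, since we have seen that $S/2$ is a retract of some $\Phi X$ with $X$ in $\cC_1$.
\end{proof}

For $m > 0$, isotropy separation now gives a homomorphism
\[
\ell: \pi^{C_2}_{m+w,w} \to \pi^{C_2}_{m+w,w}LS \cong \pi_m L_1P_{-w},
\]
and $\ell \circ \tr$ is the localization map.

\begin{prop}\label{prop:propagate}
Let $\beta$ be a lift of $\alpha \in \pi_m$ of weight $w \geq 0$, with $m > 0$ and $\ell(\beta) = 0$. For highly divisible $N$, the element $v_1^N\alpha$ has a lift $\beta_N$ of weight $w + 4N$ such that $U\beta_N = v_2^N U\beta$.
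\end{prop}

\begin{proof}
Since $\beta$ factors through $C$, it is a composite $gh$ through an object $X$ of $\cC_1$. Put $\beta_N = gvh$, where $v$ is the iterate of degree $(6N,4N)$ of a periodicity map of $X$.
\end{proof}

Call a pair $(m,w)$ with $m > 0$ \emph{good} if $\pi_mP_{-w} \to \pi_mL_1P_{-w}$ is onto. In this case, \eqref{eq:isotropy} shows that any lift of weight $w$ of an element of $\pi_m$ can be replaced by a lift in the kernel of $\ell$.

Recall that $KO \wedge P_{-w}$ is $\Sigma^{-1}KO/2^\infty$ for $w \equiv \pm 1 \pmod 8$, and $\Sigma^3 KO/2^\infty$ for $w \equiv \pm 3 \pmod 8$; see \cite{DM}. So $KO_jP_{-w}$ is $\Z/2^\infty$ for $j \equiv 3 \pmod 4$, with $\psi^3$ acting by $3^{(j+1)/2}$. The other non-zero groups have order $2$. They occur for $j \equiv 1, 2 \pmod 8$ in the first case and $j \equiv 5, 6 \pmod 8$ in the second. For odd $w$, there is an exact sequence
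\begin{equation}\label{eq:KO}
0 \to KO_{m+1}P_{-w}/(\psi^3-1) \to \pi_mL_1P_{-w} \to (KO_mP_{-w})^{\psi^3} \to 0.
\end{equation}
In particular, if $m \equiv 3 \pmod 4$ is positive, then $\pi_mL_1P_{-w}$ is a cyclic subgroup of $KO_mP_{-w}$ of order $2^{\ord_2(m+1)+1}$.

\begin{lemma}\label{lem:good}
Let $m$ and $w$ be positive.
\begin{enumerate}
\item The group $\pi_mL_1P_{-w}$ is zero if $m \equiv 1$ and $w \equiv 3 \pmod 8$, or if $(m,w) = (2,4)$.
\item The pair $(m,w)$ is good if $m \equiv 3$ and $w \equiv 5, 7 \pmod 8$.
\item The pairs $(7,7)$ and $(7,9)$ are good.
\end{enumerate}
\end{lemma}

\begin{proof}
The first case of (1) follows from \eqref{eq:KO}, as does the vanishing of $\pi_2L_1P_{-3}$. Since $\pi_6L_1S = 0$, the group $\pi_2L_1P_{-4}$ vanishes too.

Suppose that $m \equiv 3 \pmod 4$, that $w$ is odd, and that a generator of $\pi_mL_1P_{-w}$ comes from an element of $\pi_mP_{-w}^{-w+7}$ that is killed by $16$. The Adams map $\Sigma^8 S/16 \to S/16$ is a $KO$-equivalence \cite{Adams}. It therefore gives elements of $\pi_{m+8j}P_{-w}^{-w+7}$ for all $j \geq 0$, whose $KO$-Hurewicz images all have the same order. James periodicity identifies $P_{-w-8b}^{-w-8b+7}$ with $\Sigma^{-8b}P_{-w}^{-w+7}$. This skeleton injects on $KO$-homology in degrees congruent to $3$ modulo $4$. Hence $(m+8a,w+8b)$ is good for $a, b \geq 0$, provided that $\ord_2(m+8a+1) = \ord_2(m+1)$.

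The supposition holds for $(3,-1)$ and $(7,-1)$. Indeed, $\pi_3P_1^8 = \Z/8$ and $\pi_7P_1^8 = \Z/16 \oplus \Z/2$ \cite{Liu}. These groups map onto $\pi_3L_1S$ and $\pi_7L_1S$ under the Kahn--Priddy map \cite{KP}, so they map onto $\pi_3L_1P_1$ and $\pi_7L_1P_1$.

It also holds for $(3,5)$. The Bockstein differentials of \cite{BI} show that $\rho^7c_0 = 0$ in $\R$-motivic $\Ext$. They also show that, in coweight $3$, this $\Ext$ vanishes above filtration $3$ in stem $1$ and above filtration $5$ in stem $8$. So the element detected by $c_0$ realizes to $\hat\epsilon \in \pi^{C_2}_{8,5}$ with $\rho^7\hat\epsilon = 0$ and $8\hat\epsilon = 0$. Since $\pi_4$ and $\pi_4P_3$ vanish, $\hat\epsilon$ comes from a unique element of $\pi_3P_{-5}^2$, which is killed by $8$. The element $U\hat\epsilon = \epsilon$ is non-zero in $\pi_8L_1S = \Z/2$, so $\ell(\hat\epsilon)$ is a generator.

It remains to treat $(7,9)$. By \cite[Table 1]{BI}, the indeterminacy of $R(2\sigma)$ contains $\eta\rho_{15}$. So some element in the image of $\tr$ has underlying class $\eta\rho_{15}$. This is non-zero in $\pi_{16}L_1S = \Z/2$, so that element generates the cyclic group $\pi_7L_1P_{-9}$.
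\end{proof}

\begin{lemma}\label{lem:good-large}
For each $b \geq 3$, there is an $s_0 > 0$ with the following property. If $m > 0$, $m + w \geq s_0$, and $2^b$ divides neither $m+1$ nor $m+w+1$, then $(m,w)$ is good.
\end{lemma}

\begin{proof}
For odd $w$, the elements of $KO_jP_{-w}$ killed by $2^b$ form a finite group, so they come from a finite skeleton. By Bott periodicity and the Thom isomorphism, there is one even number $c$ such that $P_{-w} \to P_{-w+c}$ kills these elements for all $j$ and all odd $w$. Both ends of \eqref{eq:KO} are represented by such elements. Hence $P_{-w} \to P_{-w+2c}$ is zero on $\pi_mL_1$.

For either parity of $w$, it follows that $\pi_mL_1M \to \pi_mL_1P_{-w}$ is onto, where $M$ is a skeleton built from $c$ Moore spectra and possibly $S^{-w}$. The group $\pi_mL_1M$ is killed by $2^{2c+b}$, so it is a quotient of $\pi_{m+w+1}L_1M'$, where $M' = \Sigma^wM/2^{2c+b}$. By James periodicity, only finitely many spectra $M'$ occur. For each of them, $\pi_*L_1M'$ is finite in each degree and is obtained from $\pi_*M'$ by inverting a $v_1$-self-map. Therefore $\pi_*M' \to \pi_*L_1M'$ is onto in large degrees.
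\end{proof}

\section{The upper bound}\label{sctn:upper}

In this section we prove Theorem \ref{thm:upper}. Put $Y_l = \Sigma P_{1-2l}$. If $E$ is $BP$, $KU$, or Morava $E$-theory, then the $E$-cohomology of $P_{2l-1}$ is $x^l\cD$, where
\[
\cD = E_*[[x]]/([2](x)/x).
\]
It embeds in $\pi_*E^{tC_2} = \cD[x^{-1}]$. The norm cofiber sequence therefore gives
\[
E_*Y_l = \cD[x^{-1}]/x^l\cD,
\]
and the Hurewicz image of $\iota$ is the class of $1$. These groups are even, and they are filtered by copies of $E_*/2$.

From now on, let $E$ be Morava $E$-theory of height $2$ over $\F_4$. Let $\St$ be the small stabilizer group, regarded as a discrete group. Write $u_1$ for the deformation parameter, and let $t$ be the degree zero multiple of $x$ by a unit. Modulo $2$, the series $[2](t)$ has the form $t^2(u_1 + t^2 \cdot \text{unit})$, up to a unit. So the degree zero part of $\cD[x^{-1}]/2$ is the field $\K = \F_4((t))$, in which $u_1$ has valuation $2$. Let $\m = t\F_4[[t]]$. Since $v_1$ is invariant modulo $2$, division by $v_1^i$ gives an $\St$-equivariant isomorphism
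\begin{equation}\label{eq:EY}
E_{2i}(Y_l)/2 \cong \K/\m^{l-2i}.
\end{equation}
In the same way, a class $a \in \Ext^{f,2i}(S)$ determines a class $[a] \in H^f(\St;\K)$, which depends only on the image of $a$ in $v_1^{-1}\Ext(S/2)$. If $\iota_*a = 0$ in $\Ext(Y_l)$, then $[a]$ comes from $H^f(\St;\m^{l-2i})$.

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Suppose that $\alpha \in \pi_m$ has a lift of weight $2m+1$. Multiplication by $2$ and by $\hat\nu$ preserves this property. By Section \ref{subsctn:K}, we may therefore assume that the image of $\alpha$ in $\pi_mL_1S$ is one of the following:
\begin{enumerate}
\item the element of order $2$, with $m \equiv 7 \pmod 8$;
\item $\eta^2\rho_{8k-1}$ with $k \geq 1$, or $\eta^2\mu_{8k+1}$ with $k \geq 0$.
\end{enumerate}
The map $\iota: S \to Y_{m+1}$ kills $\alpha$. In case (1), write $m = 2i-1$. Then $\alpha$ is detected by the element of order $2$ in $\Ext^{1,2i}(S)$. No differential hits the $1$-line for $Y_{2i}$, so this contradicts Lemma \ref{lem:one-line} below.

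In case (2), write $m = 2i-3$. Compare with the $K(1)$-local Adams--Novikov spectral sequence, whose $E_2$-page is $H^*(\Z_2^\times; KU^\wedge_*)$. The comparison is injective on the $1$-line. The target has trivial $0$-line in positive degrees, so no differential hits its $3$-line there. Hence $\alpha$ is represented by a class $a \in \Ext^{3,2i}(S)$ that has the same $K(1)$-local image as $\abar_1^2\abar_{i-2}$. Since $v_1^{-1}\Ext(S/2) = H^*(\Z_2^\times;KU_*/2)$, we have $[a] = [\abar_1^2\abar_{i-2}]$.

The pair $(m,2m+1)$ is good by Lemma \ref{lem:good}. Lemma \ref{lem:no-d3} then shows that $\iota_*a = 0$ in $\Ext(Y_{2i-2})$. So $[a]$ comes from $H^3(\St;\m^{-2})$, which contradicts Lemma \ref{lem:ramification}.
\end{proof}

\begin{lemma}\label{lem:one-line}
Let $i$ be a positive multiple of $4$. The element of order $2$ in $\Ext^{1,2i}(S)$ has non-zero image in $\Ext^{1,2i}(Y_{2i})$.
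\end{lemma}

\begin{proof}
This element is represented by $d(v_1^i)/2$. Suppose that its image is the coboundary of some element of $BP_{2i}Y_{2i}$, and lift the latter to $y \in BP_{2i}Y_{2i+1}$. The kernel of $BP_*Y_{2i+1} \to BP_*Y_{2i}$ is killed by $2$, so $v_1^i\iota - 2y$ is primitive.

The leading term of a non-zero primitive in $BP_*Y_{2i+1}$ is a primitive in $BP_*/2$, and hence a power of $v_1$. So the primitives of degree $2i$ inject into the $\psi^3$-invariants of $KU_{2i}Y_{2i+1} = \Q_2/2^{2i+1}\Z_2$. These invariants form a cyclic group of order $2^{j(i)}$. Since $2$ belongs to $x\cD$, we have $2^{2i+1}\iota = 0$. Therefore $2^{2i+1-j(i)}z_i\iota$ is primitive. It has order $2^{j(i)}$, so it generates the primitives.

It follows that every primitive of degree $2i$ is divisible by $2$ in $BP_*Y_{2i+1}$. Hence $v_1^i\iota$ is divisible by $2$. But \eqref{eq:EY} takes $v_1^i\iota$ to the non-zero element $1$ of $\K/\m$.
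\end{proof}

\begin{lemma}\label{lem:no-d3}
Let $\alpha \in \pi_m$ be detected by $a \in \Ext^{3,m+3}(S)$. If $\alpha$ has a lift $\beta$ of weight $2l-1$ with $\ell(\beta) = 0$, then $\iota_*a = 0$ in $\Ext(Y_l)$.
\end{lemma}

\begin{proof}
Put $w = 2l-1$. By Lemma \ref{lem:L}, isotropy separation gives a map from $S$ to the pullback $Y'$ of $Y_l \to L_1Y_l \leftarrow H\Q$. Its fiber is $(S^{-w,-w} \wedge C)^{C_2}$. Since $\beta$ factors through $C$, the map $S \to Y'$ extends over the cofiber $S/\alpha$.

In the Adams--Novikov spectral sequence for $S/\alpha$, the image of $a$ must be hit. So it equals $d_3(y)$ for a primitive $y \in BP_{m+1}(S/\alpha)$. There are no non-zero primitives of positive degree in $BP_*H\Q$, so $y$ maps to zero in $BP_*L_1Y_l$. This group is $v_1^{-1}BP_*Y_l$ by the localization theorem \cite[Section 7.5]{Rav92}, and $BP_*Y_l$ has no $v_1$-torsion. Hence $y$ maps to zero in $BP_*Y_l$. Then $\iota_*a$ is zero on the $E_3$-page, which equals the $E_2$-page by evenness.
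\end{proof}

\begin{lemma}\label{lem:ramification}
If $i > 0$ is odd or divisible by $4$, then $[\abar_1^2\abar_i]$ does not come from $H^3(\St;\m^{-2})$.
\end{lemma}

\begin{proof}
A central element $\lambda \in \Z_2^\times$ acts on $E_{2i}$ by $\lambda^i$. It acts trivially on $\K$, since $[\lambda](t) = t$ in $\cD$. Let $\Gamma = \{\pm 1\} \times \langle -3 \rangle$, and let $\chi$ and $\zeta$ in $H^1(\Gamma;\F_2)$ be dual to $-1$ and $-3$. Then
\[
H^3(\Gamma;\K) = \K\chi^3 \oplus \K\chi^2\zeta.
\]
The restriction of $[\abar_i]$ to $\Gamma$ is $\lambda \mapsto (\lambda^i-1)/2^{j(i)}$. This is $\chi$ for $i$ odd, and $\zeta$ for $i$ divisible by $4$. So $[\abar_1^2\abar_i]$ restricts to $\chi^3$ or $\chi^2\zeta$. We will show that both coordinates of the restriction of any class in $H^3(\St;\m^{-2})$ lie in $\m$.

For the coefficient of $\chi^3$, restrict through the quaternion group $Q_8 = \langle \mathbf i, \mathbf j \rangle \subset \St$. Periodicity identifies restriction from $Q_8$ to $\{\pm 1\}$ on $H^3$ with restriction on $\hat H^{-1}$. The latter is induced by the sum over cosets $(1+\mathbf i)(1+\mathbf j)$. Each $g \in Q_8$ acts trivially on $\m/\m^2$, because $\F_4^\times$ has odd order. So $(1+g)\m^r \subseteq \m^{r+1}$ for all $r$. In addition,
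\[
(1+g)t^{-2} = \big((1+g)t^{-1}\big)^2 \in \m^0.
\]
Therefore $(1+\mathbf j)\m^{-2} \subseteq \m^0$ and $(1+\mathbf i)(1+\mathbf j)\m^{-2} \subseteq \m$.

For the coefficient of $\chi^2\zeta$, let $\omega \in \St$ have order $3$, and put $\varpi = 1+2\omega$. Then $\varpi^2 = -3$, so we can restrict through $\{\pm 1\} \times \langle\varpi\rangle$. Restriction from $H^1(\langle\varpi\rangle;-)$ to $H^1(\langle\varpi^2\rangle;-)$ is induced by $1+\varpi$. By the K\"unneth formula, the coefficient lies in $(1+\varpi)\m^{-2}$.

The element $\omega$ acts non-trivially on $E_2/(2,u_1)$ and fixes $v_1$ modulo $2$. So it acts non-trivially on $\m^2/\m^3$, which is spanned by $u_1$, and hence on $\m/\m^2$. Change the uniformizer $t$ so that it is an eigenvector for $\omega$. Since $\varpi$ commutes with $\omega$, the series $\varpi(t)/t$ lies in $\F_4[[t^3]]$. Its constant term is $1$ because $\varpi^2$ acts trivially. Hence $(1+\varpi)\m^{-2} \subseteq \m$.
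\end{proof}

\section{Mahowald invariants of periodic families}\label{sctn:values}

We now combine the two bounds.

\begin{proof}[Proof of Theorem \ref{thm:table}]
By \cite[Table 1]{BI} and \cite{Beh07}, the invariants of $2\nu$, $\sigma$, $2\sigma$, and $2\zeta_{11}$ lie in stems $8$, $14$, $16$, and $32$. So these elements have lifts of weights $5$, $7$, $9$, and $21$. By Lemma \ref{lem:good}, we can choose these lifts $\beta$ in the kernel of $\ell$. Then $\gamma = U\beta$ belongs to $R(\alpha)$ and vanishes in $\pi_*L_1S$. For $2\nu$, this singles out $\eta\sigma+\epsilon$ from the coset $\{\eta\sigma, \eta\sigma+\epsilon\}$.

For $\eta^2$, use the lift $\hat\nu^2$, which lies in the kernel of $\ell$ by Lemma \ref{lem:good}(1). For $4\nu$, use $\hat\nu^3$. For $4\zeta_{11}$, use $\hat\eta$ times the lift of $2\zeta_{11}$.

In every row, Proposition \ref{prop:propagate} gives a lift of $v_1^N\alpha$ whose underlying element is $v_2^N\gamma$. We must show that its weight is maximal.

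The elements $v_1^N\alpha$ are non-zero in $\pi_*L_1S$. Indeed, each $\alpha$ in the table corresponds to an element of $\pi_{*+1}(S/2^\infty)$ with non-zero $KO$-Hurewicz image, and composition with the Adams map on $S/16$ preserves this property. Theorem \ref{thm:upper} now settles the rows for $\eta^2$, $4\nu$, and $4\zeta_{11}$. A lift of larger weight in the row for $2\nu$ or $2\zeta_{11}$ would give one in the following row, after multiplication by $\hat\eta$. Finally, $\sigma^2$ and $\eta_4$ have Adams filtration $2$, so their Adams--Novikov filtration is at most $2$. The rows for $\sigma$ and $2\sigma$ therefore follow from Lemma \ref{lem:two-line}.
\end{proof}

\begin{lemma}\label{lem:two-line}
In the situation of Proposition \ref{prop:propagate}, suppose that $w$ is odd and that $U\beta$ has Adams--Novikov filtration at most $2$. Then $\beta_N$ has maximal weight for highly divisible $N$.
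\end{lemma}

\begin{proof}
Regard $\beta$ and $\beta_N$ as homotopy elements of $C$. By \cite[Section 7.5]{Rav92},
\[
BP_*UC = \Sigma^{-2}BP_*/(2^\infty,v_1^\infty),
\]
and $UC \to S$ is a composite of two maps that are zero on $BP$-homology. The hypothesis on $U\beta$ therefore implies that its Hurewicz image in $BP_*UC$ is non-zero.

Let $v$ be the periodicity map of $X$ used to construct $\beta_N$. The nilpotence theorem for the ring spectrum $BP \wedge U(DX \wedge X)$ shows that a $2$-power iterate of $Uv$ acts on $BP_*UX$ as a power of $v_2$. Since $v_2$ acts injectively on $BP_*UC$, the Hurewicz image of $U\beta_N$ is non-zero.

Put $w' = w+4N$, and suppose that $v_1^N\alpha$ has a lift $\beta'$ of weight $w'+1$. For highly divisible $N$, the numbers $m+2N+1$ and $m+2N+w'+2$ have fixed $2$-adic valuations. By Lemma \ref{lem:good-large}, we may take $\beta'$ to be a homotopy element of $C$ as well. The map $\Phi C \to S$ is an isomorphism on positive homotopy groups. So $\beta_N - \rho\beta'$ has trivial geometric fixed points in $\pi_*\Phi C$, and it comes from the homotopy orbits.

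By Lemma \ref{lem:L}, it follows that $U\beta_N$ factors through $\theta \wedge UC$, where $\theta: P_{-w'} \to S^{-w'}$ is the transfer. But $w'$ is odd and $BP^*P_{-w'}$ is concentrated in even degrees, so $BP \wedge \theta$ is null. Thus the Hurewicz image of $U\beta_N$ is zero, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:redshift}]
Put $m_t = |\alpha_t|$ and $\delta(t) = |R(\alpha_t)| - 3m_t$. Theorems \ref{thm:lower} and \ref{thm:upper} show that $-c \leq \delta(t) \leq 0$ whenever $m_t > 0$.

Choose $t_1$ with $3m_{t_1} > c$. Choose $b \geq 3$ such that $2^b$ divides neither $m_{t_1}+1$ nor any of the numbers $3m_{t_1}+j+1$ with $-c \leq j \leq 0$. The same then holds for every $t \equiv t_1 \pmod{2^b}$. Let $I$ be the set of those $t \geq t_1$ in this congruence class for which $3m_t - c$ is at least the constant $s_0$ of Lemma \ref{lem:good-large}.

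Choose $t_0 \in I$ at which $\delta$ attains its maximum on $I$, and put $\alpha = \alpha_{t_0}$. By Lemma \ref{lem:good-large}, the element $\alpha$ has a lift $\beta$ of maximal weight with $\ell(\beta) = 0$. Put $\gamma = U\beta$. Some iterate of the self-map that defines the family is an iterate of a normalized self-map. Hence there is an $N_0$ such that, for all positive multiples $N$ of $N_0$, Proposition \ref{prop:propagate} applies and $v_1^N\alpha = \alpha_t$ for some $t \in I$.

The lift $\beta_N$ shows that $\delta(t) \geq \delta(t_0)$. By the choice of $t_0$, equality holds. So $\beta_N$ has maximal weight, and $v_2^N\gamma = U\beta_N$ belongs to $R(v_1^N\alpha)$.
\end{proof}

\end{document}
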